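\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\gE}{g_{\R^n}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The sharp codimension in the singular PMT]{Positive mass theorem for asymptotically flat manifolds with singularities: the sharp codimension}
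\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positive mass theorem, with rigidity, for incomplete asymptotically flat manifolds whose singular set has measure zero in codimension $3-\frac2n$. Nothing else is assumed about the singularities, and there is no spin or dimension condition. This covers cones, all $r^b$-horns with $b>\frac2n$, and $L^\infty$ metrics whose singular set has zero $(n-3+\frac2n)$-dimensional Hausdorff measure. The exponent is optimal even for $L^\infty$ metrics: we construct examples of negative mass that are singular on Cantor sets of dimension arbitrarily close to $n-3+\frac2n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete asymptotically flat (AF) manifold with nonnegative scalar curvature has nonnegative ADM mass, and only Euclidean space has mass zero. This is the positive mass theorem. It is due to Schoen and Yau \cite{SY1} in low dimensions and to Witten \cite{W} for spin manifolds. For the general case we refer to Brendle and Wang \cite{BW1}, who build on Bi, Hao, He, Shi and Zhu \cite{BHHSZ} and also discuss earlier approaches.

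The theorem can fail if the metric has singularities, and one would like to know which singularities are harmless. One line of work treats isolated singularities modelled on the $r^b$-horn
\begin{equation}\label{eq-horn}
dr^2+r^{2b}g^N \quad\text{on } (0,1)\times N,
\end{equation}
where $N$ is a closed manifold. The Schwarzschild metric of negative mass has such a singularity with $b=\frac2n$; see Bray and Jauregui \cite{BJ}. Dai, Sun and Wang \cite{DSW} proved the positive mass theorem with rigidity for conical singularities, that is, for $b=1$. Their work extends the orbifold case of Ju and Viaclovsky \cite{JV} and the spin case \cite{DSW-spin}, and the latter paper also treats horns with $b>1$. For $n=3$, Miao \cite{Miao} proved that the mass is nonnegative when $b>\frac23$, under a homological assumption.

A second line of work, motivated by a conjecture of Schoen (see \cite{LM}), treats $L^\infty$ metrics. These are uniformly equivalent to a smooth metric and are smooth outside a closed set $S$. Khuri, Wang and Wang \cite{KWW} proved that the mass is nonnegative if $S$ is compact and of Hausdorff dimension less than $n-3+\frac2n$. They obtained rigidity when the Minkowski dimension of $S$ is at most $n-3+\frac1{n-1}$. Related obstructions on compact spaces are due to Wang, Wang and Xie \cite{WWX} and to Bi and Zhu \cite{BZ}. Bi and Zhu allow Ahlfors regular spaces with a Poincar\'e inequality, and suggest that codimension $3-\frac2n$ is the natural threshold. Edges of angle greater than $2\pi$ give counterexamples in codimension $2$. Where the threshold for $L^\infty$ metrics lies between $2$ and $3-\frac2n$ is posed as an open problem in \cite{KWW}.

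In this paper we find the sharp threshold in both settings, and we derive the positive results from a single theorem. The \emph{singular set} of a Riemannian manifold $(M^n,g)$ is $S=\overline M\setminus M$, where $\overline M$ is the metric completion. We call $S$ \emph{negligible} if it can be covered by countably many subsets $E_i$ so that, for suitable $r_i\in(0,1]$, the sum
\[
\sum_i r_i^{-(3-\frac2n)}\,\vol\{x\in M: d(x,E_i)<r_i\}
\]
is as small as we please.

\begin{thm}\label{thm-main}
Let $(M^n,g)$, $n\ge3$, be a connected, possibly incomplete, Riemannian manifold with an AF end. Suppose that $\Sc_g\ge0$ and that the singular set is negligible. Then the mass of the end satisfies $m(g)\ge0$. Equality holds if and only if $(M,g)$ is isometric to the complement of a compact subset of $\R^n$, and in that case $\overline M$ is isometric to $\R^n$.
\end{thm}

The other ends of $M$ are arbitrary and $S$ need not be compact. No local model, doubling property or Poincar\'e inequality is assumed near $S$. The theorem applies, for instance, if the $r$-neighborhood of $S$ has volume $o(r^{3-2/n})$. Here $o$ cannot be replaced by $O$, as the Schwarzschild metric of negative mass shows. We single out two special cases.

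\begin{cor}\label{cor-horn}
Let $(M^n,g)$ be an AF manifold with $\Sc_g\ge0$ and finitely many singular points. Suppose that near each of them $g$ is uniformly equivalent to a horn \eqref{eq-horn} with $N$ connected and $b>\frac2n$. Then $m(g)\ge0$, with equality only if $\overline M$ is isometric to $\R^n$. For every $b\in(0,\frac2n]$ there is a counterexample.
\end{cor}

\begin{cor}\label{cor-Linfty}
Let $(X^n,g_0)$ be complete and connected, and let $S\subset X$ be closed with $\mathcal H^{n-3+\frac2n}(S)=0$. Let $g$ be a smooth metric on $X\setminus S$ that is uniformly equivalent to $g_0$, has an AF end, and satisfies $\Sc_g\ge0$. Then $m(g)\ge0$. If $m(g)=0$, there is a bi-Lipschitz homeomorphism $X\to\R^n$ that is a Riemannian isometry on $X\setminus S$.
\end{cor}

Corollary \ref{cor-horn} contains the theorem of \cite{DSW}. Corollary \ref{cor-Linfty} extends the inequality of \cite{KWW} to null sets of the critical dimension, and gives rigidity under the same hypothesis as the inequality. Our second theorem shows that the dimension cannot be increased, which answers the question in \cite{KWW}.

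\begin{thm}\label{thm-example}
Let $n\ge3$ and $d>n-3+\frac2n$. There are a self-similar Cantor set $S\subset\R^n$, of Hausdorff and Minkowski dimension less than $d$, and a smooth metric $g$ on $\R^n\setminus S$, such that $g$ is uniformly equivalent to $\gE$, $\Sc_g\ge0$, and $g$ is a Schwarzschild metric of negative mass outside a ball.
\end{thm}

In particular, codimension greater than two does not suffice. One borderline case is not decided here: $L^\infty$ metrics whose singular set has dimension exactly $n-3+\frac2n$ and positive Hausdorff measure in that dimension.

To prove nonnegativity we make a conformal change by a superharmonic function that is large near $S$, as in \cite{JV,DSW,BHHSZ,KWW}. However, we do not try to make the new metric complete. We shield $S$ by a potential $h$, following Lesourd, Unger and Yau \cite{LUY}, and regard $h$ as the mean curvature of umbilic initial data, following Lee, Lesourd and Unger \cite{LLU}. For one particular conformal exponent the dominant energy condition for $h$ becomes a perfect square, and this is what allows us to reach the critical codimension. The one deep result that we use is the spacetime positive energy theorem for smooth data with one end (Theorem \ref{thm-PET}).

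For rigidity we first show that $g$ is Ricci flat and then apply Bartnik's formula for the mass in harmonic coordinates, as in \cite{DSW}. The difficulty is to control the coordinates near $S$, where no asymptotic expansion is available. We construct them from a nonlinear equation of nearly linear growth. Its solutions turn out to have bounded gradient and hence to be harmonic. This step works in every codimension greater than two.

The examples come from replacing one negative Schwarzschild singularity by many small ones, and iterating. The scaling is suggested by the way in which the masses of zero area singularities combine in \cite{BJ}.

Section \ref{sec-def} contains the definitions, and Section \ref{sec-analysis} the cut-off functions and conformal factors. The two parts of Theorem \ref{thm-main} are proved in Sections \ref{sec-nonneg} and \ref{sec-rigidity}. The counterexamples are in Section \ref{sec-sharp}.

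\section{AF manifolds with negligible singularities}\label{sec-def}

Throughout, $n\ge3$, $\omega$ is the area of the unit sphere in $\R^n$, and
\begin{equation}\label{eq-exponents}
\alpha=\frac n{n-2},\qquad \beta=\frac n{n-1},\qquad k=3-\frac2n=2+\frac1\alpha .
\end{equation}
We write $w=O_l(\rho^{a})$ if $\partial^jw=O(\rho^{a-j})$ for all $j\le l$.

\begin{defn}\label{def-AF}
A connected smooth Riemannian manifold $(M^n,g)$ without boundary, not necessarily complete, is \emph{AF} if it has a distinguished closed smooth domain $M_\infty$, diffeomorphic to $\{x\in\R^n:\rho=|x|\ge R_0\}$, on which $\Sc_g$ is integrable and
\[
g_{ij}-\delta_{ij}=O_2(\rho^{-\tau})\quad\text{for some }\tau>\tfrac{n-2}2 .
\]
Its \emph{mass} is
\[
m(g)=\frac1{2(n-1)\omega}\lim_{R\to\infty}\int_{\{\rho=R\}}(\partial_ig_{ij}-\partial_jg_{ii})\nu^j .
\]
\end{defn}

After decreasing $\tau$ we may assume that $\tau<n-2$ and that $\tau$ is not an integer. A closed set $Y\subset M$ is \emph{compact modulo the end} if $Y\setminus\{\rho>R_0\}$ is compact. A \emph{truncation} is a connected open set $\Omega\supset M_\infty$ with smooth boundary whose closure is compact modulo the end.

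Let $\F(w)=-\lim_{R\to\infty}\int_{\{\rho=R\}}\partial_\nu w$ denote the flux of a function $w$. If $v>0$, $v-1=O_2(\rho^{-\tau})$ and $\Delta v\in L^1(M_\infty)$, then $v^2g$ is AF, and the definition of the mass gives
\begin{equation}\label{eq-mass-change}
m(v^2g)=m(g)+\omega^{-1}\F(v).
\end{equation}

\begin{defn}\label{def-negligible}
Let $S=\overline M\setminus M$. For $E\subset S$ put $N_r(E)=\{x\in M:d(x,E)<r\}$. The set $S$ is \emph{negligible} if for every $\delta>0$ there are countably many $E_i\subset S$ and $r_i\in(0,1]$ with
\[
S=\bigcup_iE_i,\qquad \sum_ir_i^{-k}\vol N_{r_i}(E_i)<\delta .
\]
\end{defn}

This condition is unchanged if $g$ is replaced by a uniformly equivalent metric. It can be checked separately on countably many pieces of $S$. It also passes to a double cover $\pi:\widetilde M\to M$. Indeed, $\pi$ extends to a $1$-Lipschitz map of the completions that sends singular points to singular points, and $N_r(\pi^{-1}E)\subset\pi^{-1}N_r(E)$.

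\begin{prop}\label{prop-cases}
The singular set is negligible in the situations of Corollaries \ref{cor-horn} and \ref{cor-Linfty}. In the latter, $X\setminus S$ is connected, and its completion is $X$ with a distance that is bi-Lipschitz equivalent to that of $g_0$.
\end{prop}

\begin{proof}
The $r$-neighborhood of the tip of a horn has volume $O(r^{1+(n-1)b})$, and $1+(n-1)b>k$ exactly when $b>\frac2n$.

In Corollary \ref{cor-Linfty} we have $\mathcal H^{n-1}(S)=0$. So in a coordinate ball almost every segment in a given direction misses $S$. It follows that $X\setminus S$ is connected and dense, and that its intrinsic $g_0$-distance is the distance of $X$. This identifies the completion. Each compact subset of $S$ is covered by small balls $B(x_i,r_i)$ with $\sum r_i^{n-k}$ arbitrarily small. The set $E_i=S\cap B(x_i,r_i)$ satisfies $\vol N_{r_i}(E_i)\le Cr_i^n$, with $C$ depending on the compact subset but not on the cover.
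\end{proof}

The positive assertions of both corollaries therefore follow from Theorem \ref{thm-main}.

\section{Analysis on AF manifolds with negligible singularities}\label{sec-analysis}

In this section $(M,g)$ is AF and its singular set $S$ is negligible.

\subsection{Coverings and cut-off functions}

\begin{lem}\label{lem-cover}
Let $K\subset M$ be compact and $\delta>0$. There are sets $E_i\subset S$, numbers $s_i\in(0,1]$ and a locally Lipschitz function $\sigma\ge0$ on $M$ with the following properties, where $d_i=d(\cdot,E_i)$ and $U_i=\{x\in M:d_i(x)<4s_i\}$.
\begin{enumerate}[\rm(i)]
\item $\sum_is_i^{-k}\vol U_i<\delta$.
\item The family $\{U_i\}$ is locally finite in $M$, and no $U_i$ meets $K\cup M_\infty$.
\item $\sigma=0$ on $K\cup M_\infty$, each set $\{\sigma\le T\}$ is compact modulo the end, and $|\nabla\sigma|\le1$ almost everywhere on $\bigcap_i\{d_i\ge s_i\}$.
\end{enumerate}
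\end{lem}

\begin{proof}
We may assume that $K\supset\partial M_\infty$. Take a cover as in Definition \ref{def-negligible} with sum less than $\delta'\le8^{-k}\delta$, and put $s_i=r_i/8$. Then (i) holds.

For a compact set $K'\subset M$ choose $a,c>0$ such that the closed $a$-balls centered in $K'$ are compact and have volume at least $c$. If $U_i$ contains a point $x\in K'$, then $r_i/2>a$, so $B(x,a)\subset N_{r_i}(E_i)$ and the $i$-th term of the sum is at least $c$. Hence only finitely many $U_i$ meet $K'$, and none meets $K$ if $\delta'$ is small. Every point of $U_i$ is joined within $U_i$ to points arbitrarily close to $S$, while $M_\infty$ has positive distance from $S$. Since $U_i$ misses $\partial M_\infty$, it misses $M_\infty$. This proves (ii).

Choose a smooth $\phi_0\ge1$ such that $\phi_0^2g$ is complete \cite{NO}. The set $W'=\bigcup_i\{d_i\le s_i/2\}$ is closed in $M$ and lies in the open set $W=\bigcup_i\{d_i<s_i\}$. So there is a smooth $\phi\ge1$ with $\phi=\phi_0$ on $W'$ and $\phi=1$ outside $W$. A divergent curve of finite $\phi^2g$-length would converge to a point of some $E_i$ and would eventually lie in $W'$, which is impossible. Thus $\phi^2g$ is complete. The $\phi^2g$-distance $\sigma$ to $K\cup M_\infty$ satisfies (iii).
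\end{proof}

\begin{cor}\label{cor-cutoff}
There are locally Lipschitz functions $\eta_j:M\to[0,1]$, with supports compact modulo the end, such that $\eta_j=1$ on $M_\infty$, $\eta_j=1$ on any given compact set for large $j$, and
\[
|\nabla\eta_j|\le b_j+\frac1j\quad\text{a.e.},\qquad \int_Mb_j^{\,l}\le\frac1j\quad\text{for }1\le l\le k,
\]
for some functions $b_j\ge0$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem-cover} with $\delta=1/j$ and with $K$ running through an exhaustion of $M$. Put
\[
\eta_j=(1-\sigma/j)_+\cdot\inf_i\min\{1,(d_i/s_i-1)_+\},\qquad b_j=\sup_is_i^{-1}\mathbf 1_{U_i},
\]
where an empty infimum is $1$ and an empty supremum is $0$.
\end{proof}

\subsection{Bounded conformal changes}

Let $\Omega$ be $M$, a truncation, or the interior of $M_\infty$. Define
\[
\D(\Omega)=\{w\in H^1_{\rm loc}(\Omega):\nabla w\in L^2(\Omega),\ w\in L^{\frac{2n}{n-2}}(M_\infty)\}.
\]
By the Sobolev inequality on $M_\infty$ and the Poincar\'e inequality on compact connected domains, this is a Hilbert space with norm $\|\nabla w\|_{L^2}$. This norm controls the $L^{2n/(n-2)}(M_\infty)$ norm and the $L^2$ norm on each compact subset of the closure of $\Omega$ in $M$. Solving an equation in $\D(\Omega)$ amounts to imposing Neumann conditions everywhere except at the AF infinity.

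A function that is harmonic near infinity and has finite Dirichlet energy there differs from a constant by $O_2(\rho^{-\tau})$. This follows from the Sobolev inequality, the barrier $\rho^{-\tau}$ and Schauder estimates. We write $\|f\|_*$ for the norm of the functional $w\mapsto\int fw$ on $\D(M)$.

\begin{lem}\label{lem-conformal}
Let $f\in C_c^\infty(M)$ satisfy $\int|f|w^2\le\int|\nabla w|^2$ for all $w\in\D(M)$. Then there is a smooth function $u$, bounded between two positive constants, such that $\tilde g=u^{4/(n-2)}g$ is AF, $\Sc_{\tilde g}=u^{-4/(n-2)}(\Sc_g-f)$, and
\[
\Big|2(n-1)\omega\,\big(m(\tilde g)-m(g)\big)+\int_Mf\Big|\le\|f\|_*^2 .
\]
\end{lem}

\begin{proof}
Let $c_n=\frac{n-2}{4(n-1)}<\frac14$. The Lax--Milgram theorem gives $u\in1+\D(M)$ with $\|\nabla u\|_{L^2}\le\|f\|_*$ and
\[
\int\langle\nabla u,\nabla\zeta\rangle+c_n\int fu\zeta=0\quad\text{for all }\zeta\in\D(M).
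\]
Testing with $\min\{u,0\}$ gives $u\ge0$, and then $u>0$ by the strong maximum principle. Let $c_-$ and $c_+$ be the minimum and maximum of $\{1\}\cup u(\supp f)$. Testing with $(u-c_+)_+$ and $(c_--u)_+$ gives $c_-\le u\le c_+$. Testing with a function that vanishes near infinity and equals $1$ outside $\{\rho>R\}$, with $R$ large, gives $\F(u)=-c_n\int fu$. By \eqref{eq-mass-change}, $2(n-1)\omega(m(\tilde g)-m(g))=-\int fu$. Finally $|\int f(u-1)|\le\|f\|_*^2$.
\end{proof}

We say that $g$ is \emph{harmonically flat} if, near infinity, $g=\varphi^{4/(n-2)}\gE$ with $\varphi$ Euclidean harmonic and $\varphi\to1$. The classical density argument of Schoen and Yau carries over to our setting (compare \cite{LLU}).

\begin{lem}\label{lem-density}
If $\Sc_g\ge0$, there are harmonically flat metrics on $M$, uniformly equivalent to $g$ and of nonnegative scalar curvature, whose masses converge to $m(g)$.
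\end{lem}

\begin{proof}
Let $\chi_R$ be a standard cut-off function that is $0$ on $\{\rho\ge2R\}$ and $1$ outside $\{\rho>R\}$. Put $g_R=\chi_Rg+(1-\chi_R)\gE$ and $f=\Sc_{g_R}-\chi_R\Sc_g$. Then $f$ is supported in $\{R\le\rho\le2R\}$ and is $O(R^{-\tau-2})$. So its $L^{n/2}$ and $L^{2n/(n+2)}$ norms tend to zero as $R\to\infty$. Hence Lemma \ref{lem-conformal} applies to $(g_R,f)$ for large $R$, and $\|f\|_*\to0$.

The scalar curvature of $g_R$ equals $\partial_j(\partial_i(g_R)_{ij}-\partial_j(g_R)_{ii})+O(\rho^{-2\tau-2})$, and $\Sc_g$ is integrable on $M_\infty$. Therefore $\int f\to-2(n-1)\omega\,m(g)$. Since $m(g_R)=0$, the resulting metrics $\tilde g_R$ have the required properties.
\end{proof}

\subsection{Superharmonic functions with small flux}\label{subsec-super}

Assume that $g$ is harmonically flat. Fix a smooth function $f>0$ on $M$ that has $\int_Mf\le1$ and is a constant multiple of $\rho^{-n-1}$ near infinity.

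\begin{lem}\label{lem-super}
There is a constant $C_0$, depending only on $(M_\infty,g)$ and $f$, with the following property. Let $\epsilon\in(0,1]$ and let $\Omega$ be a truncation. Let $A_i\subset\Omega\setminus M_\infty$ be finitely many smooth compact domains. Suppose that $c_i>0$ and $\zeta_i\in\D(\Omega)$ satisfy
\[
\zeta_i=1\text{ on }A_i,\qquad 2\sum_ic_i\int_\Omega|\nabla\zeta_i|^2\le\epsilon .
\]
Then there is a smooth function $u\ge1$ on $\overline\Omega$ such that
\begin{enumerate}[\rm(i)]
\item $-\Delta u\ge\epsilon f$, and $u\ge c_i$ on $A_i$ for each $i$;
\item $u=1+a\rho^{2-n}+O_\infty(\rho^{\frac32-n})$ for some constant $a$, and $\F(u)\le2\epsilon$;
\item $u\le C_0$ on $\{2R_0\le\rho\le3R_0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_0\in\D(\Omega)$ solve the Neumann problem $-\Delta w_0=f$. Then $w_0\ge0$ and $\F(w_0)=\int_\Omega f\le1$. Let $w_i$ minimize the Dirichlet energy among functions in $\D(\Omega)$ that equal $1$ on $A_i$. Then $w_i$ is continuous, $0\le w_i\le1$, $w_i$ is harmonic off $A_i$, and
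\[
\F(w_i)=\int_\Omega|\nabla w_i|^2\le\int_\Omega|\nabla\zeta_i|^2 .
\]
Choose a smooth concave nondecreasing function $\vartheta$ on $[0,1]$ with $\vartheta(t)=2t$ near $0$ and $\vartheta=1$ near $1$. Put
\[
u=1+\epsilon w_0+\sum_ic_i\,\vartheta(w_i).
\]
This function is smooth, satisfies (i), and has $\F(u)\le2\epsilon$. Near infinity $\varphi u\to1$, and the Euclidean Laplacian of $\varphi u$ is $O_\infty(\rho^{-n-1})$. This gives the expansion in (ii).

For (iii), let $z\ge0$ be the decaying solution of $-\Delta z=f$ on $M_\infty$ with $z=0$ on $\partial M_\infty$. On $M_\infty$ we have $u\le1+\epsilon z+w$, where
\[
w=\epsilon(w_0-z)+2\sum_ic_iw_i .
\]
The function $w$ is harmonic and decays. It is nonnegative by the maximum principle, and $\F(w)\le2$. Let $G$ be the decaying harmonic function on $\{\rho\ge2R_0\}$ with boundary value $1$, and let $w_{\min}$ be the minimum of $w$ on $\{\rho=2R_0\}$. Then $w\ge w_{\min}G$, so $w_{\min}\le2/\F(G)$. The Harnack inequality now gives (iii).
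\end{proof}

\section{Nonnegativity of mass}\label{sec-nonneg}

We use the following special case of the spacetime positive energy theorem. It is due to Schoen and Yau \cite{SY2} and Eichmair \cite{E} for $3\le n\le7$, and to Brendle and Wang \cite[Theorem 1.1]{BW2} for all $n\ge4$. See also \cite{HKLZ}.

\begin{thm}\label{thm-PET}
Let $(X^n,\hat g)$ be a connected orientable Riemannian manifold that is diffeomorphic, outside a compact set, to the exterior of a ball in $\R^n$. Suppose that
\[
\hat g=(1+a\rho^{2-n})\gE+O_\infty(\rho^{\frac32-n})
\]
for some constant $a$. Let $q$ be a smooth compactly supported symmetric $2$-tensor with
\[
\tfrac12\big(\Sc_{\hat g}+(\tr q)^2-|q|^2\big)>|\dv q-d\tr q|\quad\text{on }X.
\]
Then $m(\hat g)\ge0$.
\end{thm}

For $q=\frac h{n-1}\hat g$ the hypothesis reads
\begin{equation}\label{eq-DEC}
Q(h):=\Sc_{\hat g}+\beta h^2-2|dh|_{\hat g}>0 .
\end{equation}
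The next lemma is a form of the shielding principle of \cite{LUY,LLU}.

\begin{lem}\label{lem-shield}
Let $\Omega$ be an orientable truncation, and let $\hat g$ be a smooth metric on $\overline\Omega$ with the expansion in Theorem \ref{thm-PET}. Let $G\supset M_\infty$ be open with $\overline G\subset\Omega$. Let $h\ge0$ be locally Lipschitz on $G$, zero near infinity, and such that $h\to\infty$ at $\partial G$. Suppose that $Q(h)$ is bounded below almost everywhere on $G$ by a positive continuous function on $\overline\Omega$. Then $m(\hat g)\ge0$.
\end{lem}

\begin{proof}
If $\partial\Omega$ is empty, put $X=\Omega$. Otherwise take a second copy of $\overline\Omega$, compactify its end by a point, and glue it to $\overline\Omega$ along $\partial\Omega$. This gives an orientable manifold $X$ with one end. Extend $\hat g$ to a smooth metric on $X$ in any way.

Choose $L>\sup_{M_\infty}h$ with $\Sc_{\hat g}+\beta L^2\ge1$ on $X$. Put $h_L=\min\{h,L\}$ on $G$ and $h_L=L$ on $X\setminus G$. Then $h_L$ is Lipschitz with compact support, and $dh_L=0$ almost everywhere on $\{h_L=L\}$. So $Q(h_L)$ is bounded below almost everywhere by a positive continuous function on $X$. Mollifying $h_L$ with a partition of unity, we obtain a smooth compactly supported function that satisfies \eqref{eq-DEC} everywhere. Now apply Theorem \ref{thm-PET}.
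\end{proof}

We apply this to $\hat g=v^2g$, where $v=u^{\alpha/(n-1)}$ for a positive function $u$. In
\[
v^2\Sc_{\hat g}=\Sc_g-2(n-1)\Delta\log v-(n-1)(n-2)|\nabla\log v|^2
\]
the coefficient of $|\nabla\log u|^2$ is $2\alpha-\frac{n-2}{n-1}\alpha^2=\beta$. Hence
\begin{equation}\label{eq-key}
v^2Q(h)=\Sc_g-2\alpha\frac{\Delta u}u+\beta\big(|\nabla\log u|^2+v^2h^2\big)-2v|\nabla h|,
\end{equation}
where the right side is computed in $g$. We also note that $vu^\beta=u^\alpha$.

If $h$ is a positive multiple of $u^\beta$, the last two terms of \eqref{eq-key} add up to $\beta(|\nabla\log u|-vh)^2$. So such a potential is admissible \emph{for every value of the multiple}. It will connect the end, where $h$ must vanish, to the sets $U_i$, where $h$ must blow up.

\begin{thm}\label{thm-nonneg}
Let $(M^n,g)$ be AF with negligible singular set and $\Sc_g\ge0$. Then $m(g)\ge0$.
\end{thm}

\begin{proof}
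The end $M_\infty$ is simply connected, so it lifts to the orientation cover. We may therefore assume that $M$ is orientable. By Lemma \ref{lem-density} we may also assume that $g$ is harmonically flat. Let $f$ and $C_0$ be as in Section \ref{subsec-super}, and fix $\epsilon\in(0,1]$.

\medskip\noindent\textbf{Choice of constants.}
Let $\chi:M\to[0,1]$ be smooth, with $\chi=0$ on $\{\rho\ge3R_0\}$ and $\chi=1$ outside $\{\rho>2R_0\}$. Choose first $\kappa>0$ and then $\delta>0$ so that
\begin{equation}\label{eq-kappa}
\kappa\,C_0^{\alpha+1}|\nabla\chi|\le\epsilon f\ \text{ on }M,\qquad 2(3/\kappa)^{1/\alpha}\delta\le\epsilon .
\end{equation}
Apply Lemma \ref{lem-cover} with this $\delta$ and $K=\partial M_\infty$. Put $T=1+3/\kappa$ and $Y=\{\sigma\le T\}$, and choose a truncation $\Omega\supset Y$.

\medskip\noindent\textbf{The conformal factor.}
The sets $Y\cap\{d_i\le2s_i\}$ are compact, and only finitely many of them are nonempty. For each nonempty one choose a smooth compact domain $A_i$ with
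\[
Y\cap\{d_i\le2s_i\}\subset A_i\subset\Omega\cap\{d_i<3s_i\},
\]
and put
\[
\zeta_i=\min\{1,(4-d_i/s_i)_+\},\qquad c_i=\Big(\frac3{\kappa s_i}\Big)^{1/\alpha}.
\]
Since $k=2+1/\alpha$, we have
\[
2\sum_ic_i\int_\Omega|\nabla\zeta_i|^2\le2(3/\kappa)^{1/\alpha}\sum_is_i^{-k}\vol U_i\le\epsilon .
\]
Let $u$ be given by Lemma \ref{lem-super}, and put $v=u^{\alpha/(n-1)}$ and $\hat g=v^2g$. Then $\hat g$ has the expansion in Theorem \ref{thm-PET}, and by \eqref{eq-mass-change}
\begin{equation}\label{eq-masscost}
m(\hat g)\le m(g)+\frac{2\alpha\epsilon}{(n-1)\omega}.
\end{equation}
On $A_i$ we have $v\ge v_i:=c_i^{\alpha/(n-1)}$.

\medskip\noindent\textbf{The potential.}
Let $G=\{\sigma<T\}\cap\bigcap_i\{d_i>s_i\}$. This set is open and contains $M_\infty$, and $\overline G\subset Y$. Consider the functions
\begin{align*}
h_0&=\kappa\chi u^\beta&&\text{on }G,\\
h_i&=\frac2{v_i(d_i-s_i)}&&\text{on }G\cap\{d_i\le2s_i\},\\
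h_*&=\frac2{T-\sigma}&&\text{on }G\cap\{\sigma\ge1\}.
\end{align*}
At each point of $G$ let $h$ be the largest of those that are defined there.

The domains of $h_i$ and $h_*$ miss $M_\infty$, so $\chi=1$ on them. At points of $G$ with $d_i=2s_i$ we have
\[
h_0\ge\kappa c_i^\beta=\frac{\kappa c_i^\alpha}{v_i}=\frac3{v_is_i}>h_i,
\]
and at points with $\sigma=1$ we have $h_0\ge\kappa>h_*$. Hence $h$ is locally Lipschitz. It vanishes on $\{\rho\ge3R_0\}$. It tends to infinity at $\partial G$, because every point of $\partial G$ has $\sigma=T$ or $d_i=s_i$ for some $i$.

\medskip\noindent\textbf{The energy condition.}
By Lemma \ref{lem-super}(iii) and \eqref{eq-kappa},
\begin{align*}
2v|\nabla h_0|&\le2\beta\,vh_0|\nabla\log u|+2\kappa u^\alpha|\nabla\chi|\\
&\le\beta\big(|\nabla\log u|^2+v^2h_0^2\big)+\frac{2\epsilon f}u .
\end{align*}
Almost everywhere on the respective domains,
\[
2v|\nabla h_i|\le vv_ih_i^2\le\beta v^2h_i^2,\qquad 2v|\nabla h_*|\le vh_*^2\le\beta v^2h_*^2 .
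\]
At almost every point, $h$ and $\nabla h$ agree with one of these functions and its gradient. So \eqref{eq-key} and $-\Delta u\ge\epsilon f$ give
\[
v^2Q(h)\ge2(\alpha-1)\frac{\epsilon f}u>0\quad\text{a.e. on }G.
\]
By Lemma \ref{lem-shield}, $m(\hat g)\ge0$. Letting $\epsilon\to0$ in \eqref{eq-masscost} proves the theorem.
\end{proof}

\section{Rigidity}\label{sec-rigidity}

In this section $(M,g)$ is AF with negligible singular set, and $\eta_j$, $b_j$ are as in Corollary \ref{cor-cutoff}. The first step is the variational argument of \cite{SY1}, in the form used in \cite{DSW}.

\begin{lem}\label{lem-Ricci}
If $\Sc_g\ge0$ and $m(g)=0$, then $\Ric_g=0$.
\end{lem}

\begin{proof}
Let $\gamma$ be a smooth compactly supported symmetric $2$-tensor. Put $g_t=g+t\gamma$ and $f_t=\Sc_{g_t}-\Sc_g$. The functions $f_t$ are $O(t)$ and are supported in a fixed compact set. So for small $|t|$ Lemma \ref{lem-conformal} applies to $(g_t,f_t)$, and $\|f_t\|_*=O(t)$. The resulting metric $\tilde g_t$ has nonnegative scalar curvature and is uniformly equivalent to $g$. By Theorem \ref{thm-nonneg},
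\[
0\le2(n-1)\omega\,m(\tilde g_t)=-\int_Mf_t+O(t^2)=t\int_M\langle\Ric_g,\gamma\rangle+O(t^2).
\]
Since $t$ can have either sign and $\gamma$ is arbitrary, $\Ric_g=0$.
\end{proof}

The next lemma replaces the asymptotic analysis at the cone point in \cite{DSW}.

\begin{lem}\label{lem-harmonic}
Suppose that $\Ric_g\ge0$. For each $i=1,\dots,n$ there is a harmonic function $y$ on $M$ with
\[
|\nabla y|\le2,\qquad\int_{M\setminus M_\infty}|\nabla y|^2<\infty,\qquad y=x_i+O_2(\rho^{1-\tau}).
\]
\end{lem}

\begin{proof}
Put $\theta=\frac{k-2}{2k}$ and $p=1+\theta\in(1,2)$. Choose a smooth positive function $a$ on $[0,\infty)$ such that $a=1$ on $[0,2]$, $p-2\le ta'(t)/a(t)\le0$ for all $t$, and $a(t)$ is a multiple of $t^{p-2}$ for large $t$. For tangent vectors $\xi$ put $\Phi(\xi)=\int_0^{|\xi|}ta(t)\,dt$. The eigenvalues of $D^2\Phi(\xi)$ are $a$ and $a+ta'$ at $t=|\xi|$, so they are comparable to $(1+|\xi|)^{p-2}$. We shall solve
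\begin{equation}\label{eq-nonlinear}
\dv\big(a(|\nabla y|)\nabla y\big)=0
\end{equation}
and then show that $|\nabla y|\le2$.

\medskip\noindent\textbf{Existence of a solution.}
By \cite[Theorem 3.1]{Bar} and Schauder estimates, there is a smooth function $y^0$, supported in the interior of $M_\infty$, that is harmonic near infinity and equals $x_i+O_2(\rho^{1-\tau})$. Since $|\nabla y^0|\to1$, the function $f=\dv(a(|\nabla y^0|)\nabla y^0)$ has compact support in $M_\infty$. Solve the Neumann problem $-\Delta z=f$ on $M_\infty$ with $z\in\D(\operatorname{int}M_\infty)$, and let $V$ be $\nabla z$ extended by zero. Then $V\in L^2\cap L^\infty$, and $\int f\zeta=\int\langle V,\nabla\zeta\rangle$ for all compactly supported $\zeta\in W^{1,p}(M)$.

Exhaust $M$ by smooth connected relatively compact domains $M_l$. Let $w_l$ minimize $\int_{M_l}\Phi(\nabla y^0+\nabla w)$ over $w\in W_0^{1,p}(M_l)$. Write $e(\xi)=\min\{|\xi|^2,|\xi|^p\}$. Since $\nabla y^0$ is bounded, Taylor's formula gives
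\[
\Phi(\nabla y^0+\xi)-\Phi(\nabla y^0)-D\Phi(\nabla y^0)\xi\ge c\,e(\xi)
\]
for some $c>0$. Comparing $w_l$ with $0$, and using Young's inequality and the boundedness of $V$, we get
\[
c\int e(\nabla w_l)\le\int fw_l=\int\langle V,\nabla w_l\rangle\le\frac c2\int e(\nabla w_l)+C\int|V|^2 .
\]
After subtracting constants, the $w_l$ are therefore bounded in $W^{1,p}_{\rm loc}(M)$.

For solutions of \eqref{eq-nonlinear}, a $W^{1,p}$ bound on a ball gives a bound for the H\"older norm of the gradient on a smaller ball \cite{LU,T}. The solutions are smooth because the equation is nondegenerate. So a subsequence converges, and we obtain a smooth solution $y=y^0+w$ of \eqref{eq-nonlinear} on $M$ with
\begin{equation}\label{eq-energy}
\int_Me(\nabla w)<\infty .
\end{equation}
The same estimates show that $\nabla w$ is uniformly H\"older continuous on unit balls far out in $M_\infty$. By \eqref{eq-energy} it follows that $\nabla w\to0$ as $\rho\to\infty$. Hence $t:=|\nabla y|\to1$ as $\rho\to\infty$. Outside $M_\infty$ we have $\nabla y=\nabla w$, so
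\begin{equation}\label{eq-tp}
\int_{\{t>2\}}t^p<\infty .
\end{equation}

\medskip\noindent\textbf{The gradient bound.}
Let $H=\nabla^2y$, $A=D^2\Phi(\nabla y)$ and $Z=a(t)\nabla y$. Then $\nabla Z=AH$ and $\dv Z=0$. Commuting derivatives gives
\[
\dv(\nabla_{\nabla y}Z)=\tr(HAH)+a(t)\Ric(\nabla y,\nabla y).
\]
Where $t>0$ we have $H\nu=\nabla t$ for the unit vector $\nu=\nabla y/t$. Therefore $\nabla_{\nabla y}Z=tA\nabla t$ and $\tr(HAH)\ge\langle A\nabla t,\nabla t\rangle$. It follows that
\[
\dv(A\nabla t)\ge0\quad\text{on }\{t>0\}.
\]
Let $\psi(t)=(t^\theta-2^\theta)_+$. The function $\eta_j^2\psi(t)$ has compact support, so we can use it as a test function. On $\{t>2\}$ we have $\psi^2/\psi'\le t^{1+\theta}/\theta$ and $A\le Ct^{\theta-1}$. By the Cauchy--Schwarz inequality,
\begin{align*}
\int_{\{t>2\}}\eta_j^2\,\psi'(t)\langle A\nabla t,\nabla t\rangle
&\le4\int_{\{t>2\}}\frac{\psi^2}{\psi'}\langle A\nabla\eta_j,\nabla\eta_j\rangle\\
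&\le C\int_{\{t>2\}}t^{2\theta}\big(b_j^2+j^{-2}\big).
\end{align*}
Since $2\theta k/(k-2)=1$, H\"older's inequality bounds the last expression by
\[
C\Big(\int_{\{t>2\}}t\Big)^{1-\frac2k}\Big(\int_Mb_j^k\Big)^{\frac2k}+\frac C{j^2}\int_{\{t>2\}}t .
\]
This tends to zero by \eqref{eq-tp}. Hence $\nabla t=0$ on $\{t>2\}$, and $\max\{t,2\}$ is constant on $M$. As $t\to1$ at infinity, we conclude that $t\le2$.

Now \eqref{eq-nonlinear} says that $y$ is harmonic, and \eqref{eq-energy} says that $\nabla w\in L^2(M)$. Near infinity $w$ is harmonic, so it differs from a constant by $O_2(\rho^{-\tau})$. Subtracting this constant from $y$ completes the proof.
\end{proof}

\begin{thm}\label{thm-rigidity}
If $\Sc_g\ge0$ and $m(g)=0$, then there is a Riemannian isometry from $M$ onto the complement of a compact subset of $\R^n$. It extends to an isometry $\overline M\to\R^n$.
\end{thm}

\begin{proof}
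By Lemma \ref{lem-Ricci}, $g$ is Ricci flat. Let $y_i=x_i+z_i$, $1\le i\le n$, be the functions of Lemma \ref{lem-harmonic}, and put $P=\frac12\sum_i|\nabla y_i|^2$.

We recall Bartnik's computation \cite{Bar}. Up to errors $O(\rho^{-2\tau-1})$, harmonicity gives $\partial_i\partial_iz_j=\partial_ig_{ij}-\frac12\partial_jg_{ii}$, and so
\begin{align*}
\partial_jP&=-\tfrac12\partial_jg_{ii}+\partial_j\partial_iz_i\\
&=(\partial_ig_{ij}-\partial_jg_{ii})+\partial_i(\partial_jz_i-\partial_iz_j).
\end{align*}
The last term has no flux through coordinate spheres. Thus $\F(P)=-2(n-1)\omega\,m(g)=0$.

Bochner's formula gives $\Delta P=\sum_i|\nabla^2y_i|^2$. Multiply by $\eta_j^2$, integrate by parts, and use the Cauchy--Schwarz inequality. This yields
\[
\sum_i\int_M\eta_j^2|\nabla^2y_i|^2\le8\int_MP\,|\nabla\eta_j|^2\le C\int_Mb_j^2+\frac C{j^2}\int_{M\setminus M_\infty}P,
\]
which tends to zero. So the $dy_i$ are parallel, and they are orthonormal because they are asymptotic to the $dx_i$. Hence $y=(y_1,\dots,y_n):M\to\R^n$ is a local isometry. Moreover $P=n/2$, so $M\setminus M_\infty$ has finite volume, and therefore $\int_M|\nabla\eta_j|\to0$.

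It remains to show that $y$ is injective and to identify the completion. Put
\[
n_j(\xi)=\sum_{y(x)=\xi}\eta_j(x),\qquad\xi\in\R^n .
\]
The map $y$ is proper on $\supp\eta_j$. It maps a neighborhood of the AF infinity diffeomorphically onto a neighborhood of infinity in $\R^n$. So $n_j$ is Lipschitz, $n_j-1$ has compact support, and
\begin{equation}\label{eq-nj}
\int_{\R^n}|\nabla n_j|\le\int_M|\nabla\eta_j|\to0 .
\end{equation}
By the Sobolev inequality, $n_j-1\to0$ in $L^{n/(n-1)}$. If two points had the same image, there would be a fixed ball on which $n_j\ge2$ for all large $j$. Hence $y$ is injective.

The set $Z=\R^n\setminus y(M)$ is compact, and $n_j=0$ on $Z$. So the integral of $|\nabla n_j|$ along any line that meets $Z$ is at least $1$. By \eqref{eq-nj}, almost every line in any given direction misses $Z$. Therefore $y(M)$ is dense in $\R^n$ and its intrinsic distance is the Euclidean distance.
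\end{proof}

Conversely, the complement of a compact set in $\R^n$ has mass zero, since the mass does not depend on the chart at infinity \cite{Bar}. This completes the proof of Theorem \ref{thm-main}.

\section{Sharpness}\label{sec-sharp}

\subsection{Horns}

The Schwarzschild metric $(1-\rho^{2-n})^{4/(n-2)}\gE$ on $\{\rho>1\}$ is scalar flat and has mass $-2$. Near $\rho=1$ the distance $r$ to the singular point is comparable to $(\rho-1)^{n/(n-2)}$. The volume of the $r$-neighborhood is comparable to $(\rho-1)^{(3n-2)/(n-2)}$, and hence to $r^k$.

For the last assertion of Corollary \ref{cor-horn}, consider on $(0,\infty)\times\mathbb S^{n-1}$ the metric
\[
g=\frac{ds^2}{1-2\mathfrak m(s)s^{2-n}}+s^2g_{\mathbb S^{n-1}},\qquad\Sc_g=2(n-1)s^{1-n}\mathfrak m'(s).
\]
The horn $dr^2+r^{2b}g_{\mathbb S^{n-1}}$ corresponds to $s=r^b$ and $2\mathfrak m(s)=s^{n-2}-b^2s^{n-2/b}$. If $0<b\le\frac2n$, this function is increasing and negative for small $s$. Continue it to a smooth nondecreasing function that is a negative constant for large $s$. Then $g$ is AF, has $\Sc_g\ge0$, and has negative mass.

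\subsection{Uniformly Euclidean metrics with negative mass}

Let $\epsilon>0$ be small, and let $x_1,\dots,x_N$ be a maximal $\epsilon$-separated subset of the unit sphere in $\R^n$. Put $s=\epsilon/10$. In what follows all constants depend only on $n$. We have $N\le C\epsilon^{1-n}$, and each point of $\R^n$ lies in at most $C$ of the balls $B(x_j,3\epsilon)$.

\begin{lem}\label{lem-block}
There is a constant $A>0$ such that the following holds for small $\epsilon$. Put
\[
U(t)=1+A\epsilon-t^{2-n},\qquad\mu=A\epsilon/U(3).
\]
There is a smooth positive superharmonic function $u$ on $\R^n\setminus\bigcup_jB(x_j,2s)$ with
\[
u(x)=\begin{cases}U(|x|)&\text{for }|x|\ge\frac32,\\ \mu\,U(|x-x_j|/s)&\text{near }\partial B(x_j,2s).\end{cases}
\]
\end{lem}

\begin{proof}
Fix a smooth convex function $\vartheta$ on $\R$ with $\vartheta(t)=\max\{t,0\}$ for $|t|\ge\frac12$, and put
\[
W_1(x)=\epsilon\,\vartheta\big(\epsilon^{-1}(1-|x|^{2-n})\big).
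\]
This is a smooth nonnegative function on $\R^n$, and $W_1\le C\epsilon$ on $\{|x|\le1+\epsilon\}$. It is harmonic outside the shell $\{1-\epsilon\le|x|\le1+\epsilon\}$, and $\Delta W_1\le C/\epsilon$ in the shell. The shell is covered by the balls $\overline B(x_j,2\epsilon)$.

Let $b(x)=\exp(-\Lambda/(9-|x|^2))$ for $|x|<3$, and $b=0$ elsewhere. With $l=9-|x|^2$,
\[
\Delta b=\Lambda l^{-4}\,b\,\big(4|x|^2(\Lambda-2l)-2nl^2\big).
\]
We fix $\Lambda$ so large that this is positive for $\frac1{10}\le|x|<3$. Then, for a large enough constant $B$ and any constant $A$, the function
\[
W=W_1+A\epsilon-B\epsilon\sum_jb\Big(\frac{x-x_j}\epsilon\Big)
\]
is superharmonic outside $\bigcup_jB(x_j,s)$. It equals $U(|x|)$ for $|x|\ge\frac32$. There is a constant $C_1$, independent of $A$, such that
\[
W\ge(A-C_1)\epsilon\ \text{ on }\R^n,\qquad W\le(A+C_1)\epsilon\ \text{ on }\{|x|\le1+\epsilon\}.
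\]

There is a constant $c_1\in(0,1)$ such that $U(2)\le(1-c_1)U(3)$ and $U(4)\ge(1+c_1)U(3)$ whenever $0<A\epsilon\le1$. Take $A=2C_1/c_1$ and $\epsilon\le1/A$. Then $W>0$. The harmonic function $V_j=\mu U(|x-x_j|/s)$ is positive for $|x-x_j|\ge2s$, and
\begin{align*}
V_j&\le(A-2C_1)\epsilon<W&&\text{on }\partial B(x_j,2s),\\
V_j&\ge(A+2C_1)\epsilon>W&&\text{on }\partial B(x_j,4s).
\end{align*}
The balls $\overline B(x_j,4s)$ are disjoint. Put $u=W$ outside them, and
\[
u=W-\varepsilon'\,\vartheta\Big(\frac{W-V_j}{\varepsilon'}\Big)\quad\text{on }\{2s\le|x-x_j|\le4s\},
\]
with $\varepsilon'>0$ small. This is a smoothed minimum of $W$ and $V_j$. It is a concave nondecreasing function of $(W,V_j)$, so it is superharmonic. For small $\varepsilon'$ it is positive, equals $V_j$ near the inner sphere, and equals $W$ near the outer sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-example}]
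Let $u$, $U$ and $\mu$ be as in Lemma \ref{lem-block}. For small $\epsilon$ we have $\mu\le C\epsilon<1$. Put
\[
\lambda=s\,\mu^{\frac2{n-2}},\qquad\text{so that}\quad\lambda<s\quad\text{and}\quad\lambda\le C\epsilon^{\frac n{n-2}} .
\]
Choose a diffeomorphism
\[
F:\R^n\setminus\bigcup_jB(x_j,2\lambda)\longrightarrow\R^n\setminus\bigcup_jB(x_j,2s)
\]
that is the identity outside $\bigcup_jB(x_j,4s)$, is radial about $x_j$ in $B(x_j,4s)$, and equals $x_j+\frac s\lambda(x-x_j)$ near $\partial B(x_j,2\lambda)$. The metric $g=F^*(u^{4/(n-2)}\gE)$ has nonnegative scalar curvature. By the choice of $\lambda$,
\begin{equation}\label{eq-match}
g=\begin{cases}U(|x|)^{\frac4{n-2}}\gE&\text{for }|x|\ge\frac32,\\ U(|x-x_j|/\lambda)^{\frac4{n-2}}\gE&\text{near }\partial B(x_j,2\lambda).\end{cases}
\end{equation}

The similarities $\psi_j(x)=x_j+\lambda x$ map $\overline B(0,2)$ onto disjoint balls in its interior. Let $S$ be their attractor, which is a Cantor set. The set $\overline B(0,2)\setminus S$ is tiled by the images of the compact block
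\[
\Pi=\overline B(0,2)\setminus\bigcup_jB(x_j,2\lambda)
\]
under all compositions of the $\psi_j$. Extend the coefficient matrix of $g$ to $\R^n\setminus S$ by the rule
\[
g_{ab}(\psi_j(x))=g_{ab}(x),\qquad x\in\overline B(0,2)\setminus S .
\]
By \eqref{eq-match}, $g$ is given by one and the same formula on the two sides of each sphere between two tiles. So $g$ is smooth on $\R^n\setminus S$.

Each tile is homothetic to $(\Pi,g)$, and hence $\Sc_g\ge0$. On $\overline B(0,2)\setminus S$ the matrix $(g_{ab})$ takes only the values that it takes on the compact set $\Pi$. Hence $g$ is uniformly equivalent to $\gE$. For $|x|\ge\frac32$, after a dilation of the coordinates, $g$ is the Schwarzschild metric of mass $-2(1+A\epsilon)$.

The Hausdorff and Minkowski dimensions of $S$ both equal $\log N/\log(1/\lambda)$ \cite{Hut}, and
\[
\frac{\log N}{\log(1/\lambda)}\le\frac{(n-1)\log(1/\epsilon)+C}{\frac n{n-2}\log(1/\epsilon)-C}.
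\]
As $\epsilon\to0$ the right side tends to $\frac{(n-1)(n-2)}n=n-3+\frac2n$. So the dimension is less than $d$ for small $\epsilon$.
\end{proof}

\begin{rmrk}
The construction also gives compact examples. On $\{|x|\ge2\}$ replace $U$ by $\vartheta(U)$, where now $\vartheta$ is smooth, concave and nondecreasing, is the identity on $(-\infty,U(3)]$, and is constant on $[U(4),\infty)$. The new metric is a constant multiple of $\gE$ for $|x|\ge4$, so it defines an $L^\infty$ metric on the torus $\R^n/10\mathbb Z^n$. Its scalar curvature is nonnegative off $S$ and positive somewhere. The Assouad dimension of $S$ equals its Hausdorff dimension. Hence the codimension $3-\frac2n$ in the obstruction of Bi and Zhu \cite[Theorem D]{BZ} cannot be lowered either.
\end{rmrk}

\begin{thebibliography}{99}

\bibitem{Bar} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986), 661--693.

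\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BJ} H. L. Bray and J. L. Jauregui, \emph{A geometric theory of zero area singularities in general relativity}, Asian J. Math. \textbf{17} (2013), 525--559.

\bibitem{BW1} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{BW2} S. Brendle and Y. Wang, \emph{On the spacetime positive energy theorem in arbitrary dimension}, arXiv:2604.18561.

\bibitem{DSW-spin} X. Dai, Y. Sun and C. Wang, \emph{Positive mass theorem for asymptotically flat spin manifolds with isolated conical singularities}, arXiv:2310.13285.

\bibitem{DSW} X. Dai, Y. Sun and C. Wang, \emph{Positive mass theorem for asymptotically flat manifolds with isolated conical singularities}, arXiv preprint, January 2024.

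\bibitem{E} M. Eichmair, \emph{The Jang equation reduction of the spacetime positive energy theorem in dimensions less than eight}, Comm. Math. Phys. \textbf{319} (2013), 575--593.

\bibitem{HKLZ} S. Hirsch, M. Khuri, M. Lesourd and Y. Zhang, \emph{The hyperboloidal and spacetime positive mass theorem in all dimensions}, arXiv:2604.24746.

\bibitem{Hut} J. E. Hutchinson, \emph{Fractals and self-similarity}, Indiana Univ. Math. J. \textbf{30} (1981), 713--747.

\bibitem{JV} T. Ju and J. Viaclovsky, \emph{Conformally prescribed scalar curvature on orbifolds}, Comm. Math. Phys. \textbf{398} (2023), 877--923.

\bibitem{KWW} M. Khuri, Jian Wang and Jinmin Wang, \emph{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities}, arXiv:2606.23529.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, New York, 1968.

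\bibitem{LLU} D. A. Lee, M. Lesourd and R. Unger, \emph{Density and positive mass theorems for incomplete manifolds}, Calc. Var. Partial Differential Equations \textbf{62} (2023); arXiv:2201.01328.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. \textbf{128} (2024), 257--293.

\bibitem{LM} C. Li and C. Mantoulidis, \emph{Positive scalar curvature with skeleton singularities}, Math. Ann. \textbf{374} (2019), 99--131.

\bibitem{Miao} P. Miao, \emph{Implications of some mass-capacity inequalities}, arXiv:2307.06428.

\bibitem{NO} K. Nomizu and H. Ozeki, \emph{The existence of complete Riemannian metrics}, Proc. Amer. Math. Soc. \textbf{12} (1961), 889--891.

\bibitem{SY1} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

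\bibitem{SY2} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{WWX} Jian Wang, Jinmin Wang and Z. Xie, \emph{$L^\infty$-metrics on tori and Schoen's conjecture}, arXiv:2606.21325.

\bibitem{W} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}

\end{document}
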